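\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Om}{\Omega}
\newcommand{\Ob}{\overline{\Omega}}
\newcommand{\ve}{\varepsilon}
\newcommand{\om}{\omega}
\newcommand{\uu}{\mathbf{u}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator*{\osc}{osc}

\title[Smooth Minimizers in Arnold's Problem]
{Smooth Minimizers in Arnold's Problem for the Steady Euler Equations
in Doubly Symmetric Domains}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We solve Arnold's problem of minimizing the Dirichlet energy over the
images of a given function under area-preserving diffeomorphisms, for
every smooth function with a single, nondegenerate critical point, in
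a class of planar domains containing all smooth uniformly convex
domains with two perpendicular axes of symmetry. The minimum is
attained on the orbit itself, at the stream function of a steady Euler
flow that is $C^\infty$ up to the boundary and across the stagnation
point. No smallness or stability condition is imposed. In particular,
every such domain carries a smooth isochronal flow. We start from the
reduction of the Euler system to one
elliptic equation for the stream function, with the Bernoulli function as a
second unknown. Two derivatives of this equation are then combined into a
scale-invariant identity, which rules out current sheets and the
flattening of the innermost streamlines. Smoothness at the stagnation
point is obtained from the potential theory of ellipses.
\end{abstract}
\maketitle

\section{Introduction}

This paper concerns the existence and regularity of steady flows with
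closed streamlines, when the area inside each streamline is assigned in
advance. In a bounded, simply connected domain $\Om\subset\R^2$ with
outer unit normal $\nu$, the steady incompressible Euler equations read
\begin{equation}\label{euler}
\uu\cdot\nabla\uu+\nabla p=0,\quad \dv\uu=0\quad\mbox{in }\Om,
\qquad \uu\cdot\nu=0\quad\mbox{on }\partial\Om .
\end{equation}
The same system describes a planar magnetic field in static
equilibrium. Write $\uu=\nabla^\perp\psi=(-\psi_{x_2},\psi_{x_1})$.
If the level sets of $\psi$ are nested regular curves around one
point, called the \emph{axis}, then $p+\frac12|\uu|^2$ is a function
$B(\psi)$, and \eqref{euler} becomes
\begin{equation}\label{semi}
\Delta\psi=\om(\psi)\quad\mbox{in }\Om,\qquad
\psi=\mbox{const.}\quad\mbox{on }\partial\Om,\qquad \om=B'.
\end{equation}

A perfectly conducting incompressible fluid moves $\psi$ by
area-preserving diffeomorphisms $\Phi$. This led Arnold \cite{Arnold}
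(see also \cite[Chapter III]{AK}) to the problem of minimizing
\[
E(\psi)=\frac12\int_\Om|\nabla\psi|^2\,dx
\]
over the orbit $\{\psi_0\circ\Phi\}$ of a given smooth function
$\psi_0$. A minimizer on the orbit is a smooth equilibrium with the
same topology as $\psi_0$. Such equilibria are the intended end states
of Moffatt's magnetic relaxation \cite{Moffatt}, and they are the
incompressible case of the adiabatic equilibria of Grad-Hu-Stevens
\cite{GHS}. The function $\om$ in \eqref{semi} is now an unknown. The
basic question is whether the minimum is attained: along a minimizing
sequence, streamlines may be pressed together into current sheets, and
the axis may be stretched into a segment.

In a disk, a function with one critical point has its radial
rearrangement as a minimizer \cite{AK}; see also Hao \cite{Hao} for
the smoothness of the rearranging map. In other domains,
Laurence-Stredulinsky \cite{LS3} obtained equilibria with prescribed
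topology in a weak sense, in Sobolev classes that allow singularities.
Classical solutions were constructed by perturbation in
Wirosoetisno-Vanneste \cite{WV} and Constantin-Drivas-Ginsberg
\cite{CDG}. For flows with an axis, the result of \cite{CDG} applies
when the domain and the data are close to those of a known solution
with $\om'>-\lambda_1$, where $\lambda_1$ is the first Dirichlet
eigenvalue. To our knowledge, there was no domain other than the disk
in which every function with one nondegenerate critical point was known
to have a smooth equilibrium on its orbit.

Our objective is to prove this, with a minimizer, for domains of
arbitrary elongation that are symmetric and convex in two perpendicular
directions, subject to the transversality condition \eqref{H} below.

Our formulation resembles the scheme used by Chen-Chen-Feldman \cite{CCF}
for transonic shocks past wedges. There the stream function is taken as
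a coordinate, and the Euler system is reduced to a single elliptic
equation for the position of the streamlines. The unknown transported
quantity, the entropy, enters only as a function of one coordinate and
is recovered from one extra condition per streamline. Here the
transported unknown is $B$, and the area condition takes the place of
the Rankine-Hugoniot condition.

The argument of \cite{CCF} is perturbative, and closed streamlines do
not fit into one Lagrangian chart. Our main new tool is identity
\eqref{ident}, which joins two charts with the weights $x_1^2/|x|^2$
and $x_2^2/|x|^2$. It writes $\om'(\psi)$ as a sum of squares plus a
divergence. The area condition allows $\om'(\psi)$ to be integrated by
parts, and the resulting term at the axis has a favorable sign. This
yields estimates that hold uniformly on all scales around the axis.

Several other ingredients are known. The equation for the direction of
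$\nabla\psi$ appears in Ghoussoub-Gui \cite{GG} and Hamel-Nadirashvili
\cite{HN}. Averaging over level curves to recover the profile function
goes back to \cite{GHS}, and a bootstrap argument for equations of
Grad's type is given in \cite{LS2}. Our approximate equation is of
Grad-Mercier type; see Temam \cite{Temam}.

The paper proceeds as follows. The main theorem is stated in \S2, and
the reduced equations are derived in \S3. In \S4, we solve a penalized
problem and bound its solutions in $C^{1,1}$. In \S5, we pass to the
limit and determine $\om$. The axis is treated in \S6, and \S7 lists
what is left open. Two classical facts are proved in the appendices.

In three dimensions the picture is different. Enciso and Peralta-Salas
\cite{EP} found obstructions to smooth equilibria with a given
topology, while H\"older continuous weak solutions were constructed by
convex integration in \cite{EPP}.

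\section{Mathematical Setting and the Main Theorem}

Throughout, $\Om$ is a bounded domain with $C^\infty$ boundary which is
invariant under $x_1\mapsto-x_1$ and $x_2\mapsto-x_2$ and satisfies,
for some $c_0>0$,
\begin{equation}\label{H}
x_i\nu_i\ge c_0x_i^2\qquad\mbox{on }\partial\Om,\quad i=1,2.
\end{equation}
Then each horizontal or vertical line that meets $\Om$ does so in a
symmetric interval, $0\in\Om$, and $x\cdot\nu>0$ on $\partial\Om$.
By symmetry, $\nu_i/x_i$ extends to a smooth positive function on
$\partial\Om$. For a convex domain with these symmetries, \eqref{H}
says only that the curvature is positive at the four boundary points
on the coordinate axes. Convexity is not needed: the domains
$\{x_1^2+x_2^2+kx_1^2x_2^2<1\}$ satisfy \eqref{H} for all $k\ge0$.

Let $\psi_0\in C^\infty(\Ob)$ be constant on $\partial\Om$ and have
exactly one critical point in $\Ob$, which is nondegenerate. No
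symmetry of $\psi_0$ is assumed. After a change of sign and the
addition of a constant, $\min\psi_0=0$ and $\psi_0=\ell>0$ on
$\partial\Om$. We denote the class of such functions by $\mathcal M$.
For any $\psi$, set
\[
V_\psi(t)=|\{x\in\Om:\psi(x)<t\}|,\qquad T_\psi=V_\psi',
\qquad V=V_{\psi_0},\qquad T=T_{\psi_0}.
\]
By Lemma \ref{lem-orbit}, $T$ is smooth and positive on $[0,\ell]$. Let
\begin{align*}
\mathcal O&=\{\psi_0\circ\Phi:\ \Phi\mbox{ is a $C^\infty$
diffeomorphism of }\Ob,\ \det D\Phi=1\},\\
\mathcal R&=\{\psi\in\ell+H^1_0(\Om):\ V_\psi=V\}\supset\mathcal O .
\end{align*}

\begin{theorem}[Main Theorem]\label{main}
Let $\Om$ be as above, and let $\psi_0\in\mathcal M$. Then there is
$\psi\in\mathcal O$, in particular $\psi\in C^\infty(\Ob)$, such that

{\rm (i)} $E(\psi)=\min_{\mathcal O}E=\min_{\mathcal R}E$;

{\rm (ii)} $\Delta\psi=\om(\psi)$ with $\om\in C^\infty([0,\ell])$, so
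that $\nabla^\perp\psi$ is a smooth solution of \eqref{euler};

{\rm (iii)} $\psi$ is even in each variable, and $\psi_{x_i}/x_i$ is
smooth and positive on $\Ob$, $i=1,2$.
\end{theorem}

\begin{remark}
By the coarea formula, $T_\psi(t)=\int_{\{\psi=t\}}|\nabla\psi|^{-1}dl$
is the period of the streamline $\{\psi=t\}$. Composing $\psi_0$ with
an increasing function, we can realize any smooth $T>0$ on $[0,\ell]$
with $\int_0^\ell T=|\Om|$. Hence every such period profile, or safety
factor profile in the language of plasma physics, belongs to a smooth
equilibrium in $\Om$.
\end{remark}

\begin{remark}
Constant $T$ gives a smooth \emph{isochronal} flow in $\Om$, in which
all particles have the same period. As far as we know, the only simply
connected domains previously known to carry such flows were ellipses
and their small deformations; see \cite{CDG} and Drivas-Elgindi
\cite{DE}.
\end{remark}

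Below, $c$ and $C$ denote positive constants depending only on $\Om$
and $\psi_0$. Any further dependence is shown by a subscript.

\section{Reduction of the Euler System in Two Lagrangian Charts}

We call $\psi\in C^1(\Ob)\cap C^\infty(\Ob\setminus\{0\})$
\emph{admissible} if it is even in each variable, equals $\ell$ on
$\partial\Om$, and satisfies
\[
\Delta\psi=\om(\psi),\qquad A_i:=\frac{\psi_{x_i}}{x_i}>0\quad(i=1,2)
\qquad\mbox{in }\Ob\setminus\{0\}
\]
for some $\om\in C^\infty((m,\ell])$, where $m=\psi(0)$. The functions
$A_i$ are smooth across the coordinate axes by symmetry. We write
$q=|\nabla\psi|$, $\nu=\nabla\psi/q$, $\tau=\nabla^\perp\psi/q$, and
$\Gamma_t=\{\psi=t\}$. The curves $\Gamma_t$ are star-shaped.

In $\Om\cap\{x_1>0\}$, use the Lagrangian coordinates
$(y_1,y_2)=(x_2,\psi)$ and the potential $x_1=\phi(y)$, as in
\cite{CCF}. Then
\[
\phi_{y_1}=-w,\qquad \phi_{y_2}=\frac1{\psi_{x_1}},\qquad
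\mbox{where }w:=\frac{\psi_{x_2}}{\psi_{x_1}}.
\]
The first momentum equation becomes $(u_1)_{y_1}+p_{y_2}=0$, that is,
\begin{equation}\label{lag}
\Big(\frac{\phi_{y_1}}{\phi_{y_2}}\Big)_{y_1}
+\Big(B(y_2)-\frac{1+\phi_{y_1}^2}{2\phi_{y_2}^2}\Big)_{y_2}=0,
\end{equation}
and the area $V_\psi(t)=2\int\phi(y_1,t)\,dy_1$ is linear in $\phi$.
Differentiation of \eqref{lag} in $y_1$ removes the unknown $B$, and
differentiation in $y_2$ isolates $B''=\om'$. Since we need the chart
on $\{x_2>0\}$ at the same time, we write the two results in the
$x$-coordinates:
\begin{align}
&\dv(\psi_{x_1}^2\nabla w)=0,\label{eq-w}\\
&\Delta a_i+\frac2{x_i}\partial_{x_i}a_i+|\nabla a_i|^2=\om'(\psi),
\qquad a_i:=\log A_i .\label{eq-a}
\end{align}
Both follow directly from $\Delta\psi_{x_i}=\om'(\psi)\psi_{x_i}$. If
$\theta$ is a local branch of the argument of $\nabla\psi$, then
\begin{equation}\label{angle}
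q^2\nabla\theta=q\,D^2\psi\,\tau=\psi_{x_1}^2\nabla w .
\end{equation}
Thus \eqref{eq-w} and its counterparts in the other half-domains say
that $\dv(q^2\nabla\theta)=0$.

The function $\om$ is recovered from the period. Indeed, $T_\psi(t)$ is
the flux of $\nabla\psi/q^2$ through $\Gamma_t$, and
$\dv(\nabla\psi/q^2)=(2\psi_{\tau\tau}-\om)/q^2$, where
$\psi_{\tau\tau}:=\tau\cdot D^2\psi\,\tau=q\,\tau\cdot\nabla\theta$.
The divergence theorem and the coarea formula give
\begin{equation}\label{eq-om}
\om(t)\int_{\Gamma_t}\frac{dl}{q^3}
=2\int_{\Gamma_t}\frac{\psi_{\tau\tau}}{q^3}\,dl-T_\psi'(t).
\end{equation}

To join the two charts, set $\chi_i=x_i^2/|x|^2$ and
\[
H=\sum_{i=1,2}\chi_i|\nabla a_i|^2,\quad
Y=\sum_{i=1,2}\chi_i\Big(\nabla a_i+\frac{2a_i\,x}{|x|^2}\Big),\quad
I(t)=\int_{\Gamma_t}Y\cdot\nu\,dl .
\]

\begin{lemma}\label{lem-ident}
Every admissible function satisfies
\begin{equation}\label{ident}
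\om'(\psi)=H+\dv Y\qquad\mbox{in }\Ob\setminus\{0\}.
\end{equation}
\end{lemma}

\begin{proof}
We have $\nabla\chi_i+2\chi_ix/|x|^2=2x_ie_i/|x|^2$ and
$\dv(\chi_ix/|x|^2)=0$. Hence
\[
\dv Y=\sum_{i=1,2}\chi_i\Big(\Delta a_i+\frac2{x_i}\partial_{x_i}a_i\Big).
\]
Now use \eqref{eq-a} and $\chi_1+\chi_2=1$.
\end{proof}

\section{A Penalized Problem to Determine $\psi$}

For small $\ve>0$, we minimize over $\ell+H^1_0(\Om)$ the functional
\[
J_\ve(\psi)=E(\psi)+\frac1{2\ve}\int_\R(V_\psi-V)^2\,dt .
\]

\subsection{Existence of an admissible minimizer}

\begin{lemma}\label{lem-pen}
$J_\ve$ has an admissible minimizer $\psi$ with $m\ge0$ and
\begin{equation}\label{pen}
V_\psi=V-\ve\om\qquad\mbox{on }[m,\ell].
\end{equation}
Moreover, $\om$ is Lipschitz, $\psi\in W^{3,p}(\Om)$ for all
$p<\infty$, and $A_i\ge c_\ve>0$ on $\Ob$.
\end{lemma}

\begin{proof}
{\bf 1.} From $|a-b|=\int_\R(1_{a<t}-1_{b<t})^2dt$ we obtain
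\[
\int_\R(V_\psi-V)^2dt=\iint_{\Om\times\Om}
\Big(|\psi(x)-\psi_0(x')|-\frac12|\psi(x)-\psi(x')|\Big)dx\,dx'
+\mbox{const.}
\]
So the penalty is continuous on $L^1(\Om)$, and a minimizer exists.
Truncation to $[0,\ell]$ does not increase $J_\ve$. Steiner
symmetrization of $\ell-\psi$ in $x_1$, and then in $x_2$, preserves
$V_\psi$ and $H^1_0(\Om)$ and does not increase $E$ \cite{Kawohl}.
We may therefore assume that $0\le\psi\le\ell$ and that $\psi$ is even
in $x_i$ and nondecreasing in $|x_i|$, $i=1,2$.

The function $s\mapsto\int_\Om|s-\psi_0|\,dx'$ has the continuous
derivative $2V(s)-|\Om|$. The second term of the double integral is
concave in $\psi$, with supergradient $|\Om|-2V^\sharp(\psi)$, where
$V^\sharp(t)=\frac12(V_\psi(t)+V_\psi(t+))$. Variations of both signs
then give
\begin{equation}\label{EL}
\ve\Delta\psi=V(\psi)-V^\sharp(\psi).
\end{equation}
Hence $\psi\in W^{2,p}(\Om)$ for all $p<\infty$. The constant $\ell$
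does not solve \eqref{EL}.

{\bf 2.} Let $k^2=\max T/\ve$. Since $V^\sharp\le V(\ell)$, we have
$\Delta(\ell-\psi)\le k^2(\ell-\psi)$. By the strong maximum principle
and Hopf's lemma, $\psi<\ell$ in $\Om$ and $q>0$ on $\partial\Om$.
In $\Om\cap\{x_i>0\}$, the function $V^\sharp(\psi)$ is nondecreasing
in $x_i$, so that $\Delta\psi_{x_i}\le k^2\psi_{x_i}$ weakly. By
\eqref{H}, $\psi_{x_i}\ge c_\ve\sinh(kx_i)$ on the boundary of this
set. The weak maximum principle gives the same inequality inside.

{\bf 3.} Thus $x\cdot\nabla\psi\ge c_\ve|x|^2$, and $V^\sharp=V_\psi$.
With the polar angle $\vartheta$,
\[
T_\psi(t)=\int_{\Gamma_t}\frac{|x|^2}{x\cdot\nabla\psi}\,d\vartheta\le C_\ve .
\]
So $\om:=(V-V_\psi)/\ve$ is Lipschitz, and $\psi\in W^{3,p}(\Om)$.
If $\psi$ is $C^{n,\alpha}$ on $\Ob\setminus\{0\}$, then $V_\psi$ is
$C^{n,\alpha}$ on $(m,\ell]$, and \eqref{EL} shows that $\psi$ is
$C^{n+2,\alpha}$ on $\Ob\setminus\{0\}$. Hence $\psi$ is admissible.
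\end{proof}

In the rest of \S4, $\psi$ is this minimizer and $\ve$ is sufficiently
small. By \eqref{pen},
\begin{equation}\label{ends}
T_\psi=T-\ve\om',\qquad \om(\ell)=0,\qquad \ve\om(m)=V(m).
\end{equation}
Since $J_\ve(\psi)\le E(\psi_0)$,
\begin{equation}\label{energy}
\int_\Om q^2dx+\ve\int_m^\ell\om^2dt+\frac1\ve\int_0^mV^2dt\le C .
\end{equation}
In particular, $m\to0$ and $V_\psi\to V$ in $L^2$ as $\ve\to0$. Define
\[
\Theta(t)=\int_{\Gamma_t}q\,dl+\frac\ve2\om(t)^2\ge0 .
\]
As $\int_{\Gamma_t}q\,dl=\int_m^t\om T_\psi$, relations \eqref{ends}
and \eqref{energy} give
\begin{equation}\label{Theta}
\Theta'=\om T,\qquad \Theta(m)=\frac12V(m)\om(m),\qquad
\int_m^\ell\Theta\,dt\le C .
\end{equation}

\subsection{$H^1$ estimate for $a_i$}

We use the following form of Poincar\'e's inequality. Let $O$ be a
bounded connected Lipschitz domain, and let $v>0$ satisfy
$\int_Ov\ge c$ and $\int_Ov^2\le C$. Then $|\log v|\le C_O$ on a set of
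measure at least $c_O$, and therefore
\begin{equation}\label{poinc}
\|\log v\|_{H^1(O)}\le C_O\big(1+\|\nabla\log v\|_{L^2(O)}\big).
\end{equation}
Set $\Om_i^d=\Om\cap\{x_i>d\}$ for small $d>0$, and $D=\int_\Om H\,dx$.
Since $A_i$ is the average of $\psi_{x_ix_i}$ over a segment,
$a_i\in W^{1,p}$ near the origin for all $p<\infty$. So $D$ is finite.

\begin{lemma}\label{lem-H1}
The following estimates hold:
\begin{gather}
c\le\om(m)\le C,\qquad D+\ve\int_m^\ell(\om')^2dt\le C,\label{H1a}\\
\|\log\psi_{x_i}\|_{H^1(\Om_i^d)}\le C_d,\label{H1b}\\
\Theta'\le I+C+C\Theta\qquad\mbox{on }(m,\ell].\label{H1c}
\end{gather}
\end{lemma}

\begin{proof}
{\bf 1.} By Rellich's identity, the coarea formula, \eqref{pen}, and
\eqref{Theta},
\[
\frac12\int_{\partial\Om}q^2\,x\cdot\nu\,dl
=\int_\Om\Delta\psi\;x\cdot\nabla\psi\,dx=2\int_m^\ell\om V_\psi\,dt
\le2\int_m^\ell\frac VT\,\Theta'dt\le C\Theta(\ell)+C .
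\]
The left-hand side is at least $c\,\Theta(\ell)^2$, so that
$\Theta(\ell)\le C$. Writing $\om T'=(T'/T)\Theta'$ and integrating by
parts, we also have
\begin{equation}\label{lot}
\Big|\int_m^t\om T'\,ds\Big|\le C\big(1+\Theta(m)+\Theta(t)\big).
\end{equation}

{\bf 2.} We have
$\int_\Om x_i\psi_{x_i}dx=\int_\Om(\ell-\psi)\,dx=\int_0^\ell V_\psi\,dt\ge c$.
By \eqref{energy}, the strip $\{|x_i|\le d\}$ contributes at most $Cd$
to the first integral. Thus \eqref{poinc} applies and gives
\begin{equation}\label{H1d}
\|\log\psi_{x_i}\|_{H^1(\Om_i^d)}\le C_d(1+\sqrt D).
\end{equation}
On $\partial\Om$ we have $\psi_{x_i}=q\nu_i$. The trace theorem,
\eqref{H}, and symmetry yield
$\int_{\partial\Om}|\log q|\,dl\le C(1+\sqrt D)$.

{\bf 3.} Let $\kappa$ be the curvature of $\partial\Om$. There
$D^2\psi\,\tau=q_\tau\nu+\kappa q\tau$ and $\Delta\psi=\om(\ell)=0$,
so that $D^2\psi\,\nu=q_\tau\tau-\kappa q\nu$. Hence, on $\partial\Om$,
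\[
a_i=\log q+\log\frac{\nu_i}{x_i},\qquad
\chi_i\partial_\nu a_i=\frac{\chi_i\tau_i}{\nu_i}\,\partial_\tau\log q
-\chi_i\Big(\kappa+\frac{\nu_i}{x_i}\Big).
\]
All the coefficients are smooth by \eqref{H}. Integrating by parts
along $\partial\Om$ and using Step 2, we get
$|I(\ell)|\le C(1+\sqrt D)$.

{\bf 4.} Integrate \eqref{ident} over $\{\psi<t\}\setminus B_r(0)$.
Since $\nabla a_i\in L^2$, we can let $r\to0$ along a sequence on which
$\int_{\partial B_r}|\nabla a_i|\,dl\to0$. The flux of $Y$ through
$\partial B_r$ then tends to $2\pi(a_1+a_2)(0)$. By \eqref{ends}, the
integral of the left-hand side of \eqref{ident} tends to
$\int_m^t\om'(T-\ve\om')\,ds$. After an integration by parts,
\begin{equation}\label{master}
\om(t)T(t)-I(t)=F_0+\int_{\{\psi<t\}}H\,dx+\ve\int_m^t(\om')^2ds
+\int_m^t\om T'\,ds,
\end{equation}
where $F_0=\om(m)T(m)-2\pi\log(A_1A_2)(0)$. Take $t=\ell$. By Steps 1
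and 3,
\begin{equation}\label{master2}
F_0+D+\ve\int_m^\ell(\om')^2dt\le C\big(1+\sqrt D+V(m)\om(m)\big).
\end{equation}
Since $\om(m)=A_1(0)+A_2(0)$, we have
$F_0\ge c\,\om(m)-4\pi\log\om(m)$. As $V(m)\to0$, the last two terms in
\eqref{master2} can be absorbed, and \eqref{H1a} follows. Then
\eqref{H1d} gives \eqref{H1b}. Finally, the left-hand side of
\eqref{master2} is now at most $C$, so \eqref{master} and \eqref{lot}
give \eqref{H1c}.
\end{proof}

\subsection{$C^0$ estimate for $\psi$ near the axis}

By \eqref{ends} and \eqref{H1a},
\begin{equation}\label{holder}
c\ve\le m\le C\ve,\qquad |\om(t)-\om(s)|\le C\sqrt{|t-s|/\ve}.
\end{equation}

\begin{lemma}\label{lem-C0}
For $x\in\Ob$ and $t\in[m,\ell]$,
\[
c|x|^2\le\psi(x)\le C(\ve+|x|^2),\qquad \Theta(t)\le Ct,\qquad
\int_{\{\psi<t\}}q^2dx\le Ct^2 .
\]
\end{lemma}

\begin{proof}
By \eqref{holder}, $|V_\psi-V|=\ve|\om|\le C\sqrt{\ve t}$ on $[m,\ell]$.
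Hence $V_\psi(t)\le Ct$, and we can fix $t_0=C\ve\ge2m$ such that
$V_\psi(t/2)\ge ct$ for $t\in[t_0,\ell]$. On $[m,t_0]$ we have
$|\om|\le C$, and so $\Theta\le C\ve$. Let
$K=1+\max_{[m,\ell]}\Theta(t)/t$. By the coarea formula,
$\int_{\{\psi<t\}}q^2\le Kt^2$.

{\bf 1.} Suppose that $t=\psi(x)\ge t_0$. By monotonicity,
$f=(t-\psi)_+$, extended by zero outside $\Om$, is supported in the
cross $\{z:\min(|z_1|,|z_2|)\le|x|\}$. Each line parallel to $(1,1)$
meets this cross in a set of length at most $6|x|$. Poincar\'e's
inequality on these lines gives
\[
ct^3\le\frac{t^2}4V_\psi\Big(\frac t2\Big)\le\int f^2
\le36|x|^2\int|\nabla f|^2\le36|x|^2Kt^2 .
\]
Thus
\begin{equation}\label{upper}
\psi(x)\le CK|x|^2\qquad\mbox{whenever }\psi(x)\ge t_0 .
\end{equation}

{\bf 2.} For $t\ge t_0$,
\[
\int_{t_0}^tI\,ds=\int_{\{t_0<\psi<t\}}\sum_i\chi_i\nabla a_i\cdot\nabla\psi\,dx
+2\int_{t_0}^t\int_{\Gamma_s}\sum_i\chi_ia_i\,d\vartheta\,ds .
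\]
The first term is at most $\sqrt{DK}\,t$. On $\Gamma_s$, the concavity
of the logarithm and \eqref{upper} give
\[
\sum_i\chi_ia_i\le\log\frac{x\cdot\nabla\psi}{|x|^2}
\le\log\frac{CK\,x\cdot\nabla\psi}{s}.
\]
Also $\int_{\Gamma_s}x\cdot\nabla\psi\,d\vartheta\le\int_{\Gamma_s}q\,dl\le Ks$.
By Jensen's inequality, the second term is at most $4\pi t\log(CK^2)$.
Integration of \eqref{H1c} now yields
\[
\Theta(t)\le C\sqrt K\,t+C\int_{t_0}^t\Theta\,ds .
\]
By Gronwall's inequality, $K\le C\sqrt K$. Hence $K\le C$, which proves
the upper bounds.

{\bf 3.} For the lower bound we may assume that $t=\psi(x)\le\ell/2$.
Each $\Gamma_s$ with $t<s<2t$ encloses $0$ and $x$, so its length is at
least $|x|$. Therefore
\[
t|x|\le\int_{\{\psi<2t\}}q\,dx\le\big(Ct^2\,V_\psi(2t)\big)^{1/2}\le Ct^{3/2}.
\qedhere
\]
\end{proof}

\subsection{Continuity estimate for $w$}

\begin{lemma}\label{lem-osc}
Let $x^*\in\Ob$ satisfy $r:=|x^*|\ge\sqrt\ve$ and $x_1^*\ge|x_2^*|$. Then
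\[
\osc_{\Om\cap B_{\delta r}(x^*)}w\le C|\log\delta|^{-1/2}
\qquad\mbox{for }0<\delta<10^{-2}.
\]
\end{lemma}

\begin{proof}
Replace $\psi(x)$ by $\psi(rx)/r^2$ and $\Om$ by $\Om'=\Om/r$. All
balls in this proof are centered at $x^*/r$. Note that $x_1>1/5$ on
$B_{1/2}$.

{\bf 1.} We claim that $\|\nabla\psi\|_{L^2(\Om'\cap B_{1/2})}\le C$ and
that $\log\psi_{x_1}$ agrees on $\Om'\cap B_{1/2}$ with a function $a$
such that $\|a\|_{H^1(B_{1/2})}\le C$.

By Lemma \ref{lem-C0}, we now have $c|x|^2\le\psi\le C(1+|x|^2)$. So
there are fixed $R\ge2$ and $r_0>0$ such that, if $r<r_0$, the rectangle
$O=(\frac15,R)\times(-2,2)$ has its closure in $\Om'$ and
$\psi(R,x_2)-\psi(\frac15,x_2)\ge1$ for $|x_2|\le2$. Then
$\int_O\psi_{x_1}\ge4$. Lemma \ref{lem-C0} gives
$\int_O|\nabla\psi|^2\le C$. The bound on $D$ is scale-invariant and
$\chi_1\ge c$ on $O$, so $\int_O|\nabla\log\psi_{x_1}|^2\le C$. The
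claim follows from \eqref{poinc}. If $r\ge r_0$, it follows from
\eqref{energy}, \eqref{H1b}, and the Sobolev extension theorem.

{\bf 2.} Choose $\bar w$ with $\|\bar w\|_{C^2(B_{1/2})}\le C$ and
$\bar w=\nu_2/\nu_1=w$ on $\partial\Om'\cap B_{1/2}$; take $\bar w=0$
if $r<r_0$. Extend $W=w-\bar w$ by zero to $B_{1/2}$. Testing
\eqref{eq-w} with $W$ times the square of a cutoff function gives
\[
\int_{B_{3/8}}e^{2a}(W^2+|\nabla W|^2)
\le C\int_{\Om'\cap B_{1/2}}\psi_{x_1}^2(1+w^2)\le C .
\]
Hence there is $\rho\in(\frac14,\frac38)$ with
\[
\int_{\partial B_\rho}\big(a^2+|\nabla a|^2+e^{2a}(W^2+|\nabla W|^2)\big)\,dl\le C .
\]
On this circle, first $|a|\le C$ and then $|W|\le C$. By the maximum
principle for \eqref{eq-w}, $|w|\le C$ in $\Om'\cap B_{1/4}$.

{\bf 3.} Write \eqref{eq-w} as $\Delta w=-2\nabla a\cdot\nabla w$ and
test in the same way in $B_{1/4}$. Since $W$ is now bounded, we obtain
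$\int_{B_{1/8}}|\nabla W|^2\le C$. By the Courant-Lebesgue lemma, there
is $\rho\in(\delta,\sqrt\delta)$ with
$\osc_{\partial B_\rho}W\le C|\log\delta|^{-1/2}$. If $\partial\Om'$
meets $B_\rho$, it also meets $\partial B_\rho$, and $W=0$ on it. In
either case, the oscillation of $w$ on $\partial(\Om'\cap B_\rho)$ is at
most $C|\log\delta|^{-1/2}+C\rho$. The maximum principle completes the
proof.
\end{proof}

\subsection{$C^{1,1}$ estimate for $\psi$}

\begin{lemma}\label{lem-C11}
$N:=\max_{\Ob}|D^2\psi|\le C$, where $|\cdot|$ is the operator norm.
\end{lemma}

\begin{proof}
{\bf 1.} Let $\Lambda=|D^2\psi\,\tau|$. The matrix
$D^2\psi-\om\,\nu\otimes\nu$ is symmetric and trace-free, so its norm is
$\Lambda$. Thus $|D^2\psi|\le|\om|+\Lambda$. We claim that
\begin{equation}\label{om-bd}
\max|\om|\le2\sup\Lambda+C .
\end{equation}
By \eqref{ends} and \eqref{H1a}, we may assume that the maximum is
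positive and attained at some $t\in(m,\ell)$. There $\om'=0$ and
$\om\om''\le0$. By \eqref{ends}, $T_\psi(t)=T(t)$ and
$\om T_\psi'\ge-C|\om|$ at $t$. By Lemma \ref{lem-C0},
\[
c\le T_\psi(t)^2\le\int_{\Gamma_t}q\,dl\int_{\Gamma_t}\frac{dl}{q^3}
\le C\int_{\Gamma_t}\frac{dl}{q^3}.
\]
Multiplying \eqref{eq-om} by the sign of $\om(t)$ gives \eqref{om-bd}.
Hence $N\le3\sup\Lambda+C$.

{\bf 2.} By Lemma \ref{lem-C0}, $\tilde\psi(x)=\psi(\sqrt\ve x)/\ve$ is
bounded on $B_2(0)$. It solves $\Delta\tilde\psi=\om(\ve\tilde\psi)$,
and $s\mapsto\om(\ve s)$ is bounded in $C^{1/2}$ on the relevant range
by \eqref{H1a} and \eqref{holder}. Interior estimates give
$|D^2\psi|\le C$ on $B_{\sqrt\ve}(0)$.

{\bf 3.} Suppose that $N$ is large. By Steps 1 and 2, there is $x^*$
with $\Lambda(x^*)\ge N/4$ and $r=|x^*|\ge\sqrt\ve$. After reflecting
and possibly exchanging the coordinates, $x_1^*\ge|x_2^*|$. Let
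$v_*=\psi_{x_1}(x^*)$. Taylor's formula on the segment from $x^*$ to
$x^*-he_1$, with $h=r/\sqrt N$, gives
$v_*h-\frac12Nh^2\le\psi(x^*)\le Cr^2$. Thus $v_*\le Cr\sqrt N$.

Let $\rho=cv_*/N\le Cr/\sqrt N$ with $c$ small. On
$\Om\cap B_\rho(x^*)$, the function $\psi_{x_1}/v_*$ takes values in
$[\frac12,\frac32]$ and has Lipschitz constant at most $1/\rho$. If this
ball meets $\partial\Om$, then $r\ge c$, and the boundary values
$\nu_2/\nu_1$ of $w$ are bounded in $C^2$ there. The scaled interior
and boundary gradient estimates for \eqref{eq-w}
(see \cite[\S8.11]{GT}) give
\[
|\nabla w(x^*)|\le C\Big(\frac1\rho\osc_{\Om\cap B_\rho(x^*)}w+1\Big).
\]
By \eqref{angle}, $\Lambda\le\psi_{x_1}|\nabla w|$. Lemma \ref{lem-osc}
therefore yields
\[
\frac N4\le\frac{CN}{\sqrt{\log N}}+C\sqrt N,
\]
which bounds $N$.
\end{proof}

\section{Determination of the Vorticity Function $\om$}

From now on, the functions of \S4 are denoted by $\psi^\ve$ and
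$\om^\ve$. The passage to the limit has three steps.

{\bf 1.} By Lemma \ref{lem-C11}, a subsequence of $\psi^\ve$ converges
in $C^1(\Ob)$ to some $\psi\in C^{1,1}(\Ob)$, even in each variable.
By \eqref{energy} and the $L^1$ continuity of the penalty,
$\psi\in\mathcal R$. For each $\tilde\psi\in\mathcal R$, we have
$E(\psi^\ve)\le J_\ve(\tilde\psi)=E(\tilde\psi)$. So $\psi$ minimizes
$E$ on $\mathcal R$. By Lemma \ref{lem-C0},
\begin{equation}\label{quad}
c|x|^2\le\psi\le C|x|^2 .
\end{equation}

{\bf 2.} By \eqref{H1b}, $\log\psi_{x_i}\in H^1(\Om_i^d)$. Trudinger's
exponential inequality then gives $\psi_{x_i}^{-2}\in L^1(\Om_i^d)$. If
the Lipschitz function $\psi_{x_i}$ vanished at some $x^0\in\Ob$ with
$x_i^0>0$, we would have $\psi_{x_i}^{-2}\ge c|x-x^0|^{-2}$, which is not
integrable. Hence $\psi_{x_i}>0$ on $\Ob\cap\{x_i>0\}$, and the origin is
the only critical point.

Each $\Gamma_t$ is thus a periodic orbit of the Lipschitz field
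$\nabla^\perp\psi$, with period $T(t)\le C$. The time derivative of
$\log q$ along it is bounded by $\|D^2\psi\|_{L^\infty}$. So $q$ is
comparable on $\Gamma_t$ to its time average, which is the length of
$\Gamma_t$ divided by $T(t)$. This gives the lower bound in
\begin{equation}\label{speed}
c|x|\le q\le C|x| .
\end{equation}

The functions $\om^\ve$ are uniformly bounded, so their primitives
$B^\ve$ with $B^\ve(\ell)=0$ converge uniformly, along a subsequence, to
a Lipschitz function $B$. Passing to the limit in
$\Delta\psi^\ve\nabla\psi^\ve=\nabla(B^\ve(\psi^\ve))$ gives
$\Delta\psi=\om(\psi)$ a.e., with $\om=B'\in L^\infty$. The equation
$\dv(q^2\nabla\theta)=0$ also passes to the limit. The derivation of
\eqref{eq-om} is valid for $C^{1,1}$ functions, so \eqref{eq-om} holds
for a.e.\ $t$, now with the smooth function $T_\psi=T$.

{\bf 3.} Suppose that $\psi$ is locally $C^{n,\alpha}$ on
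$\Ob\setminus\{0\}$, as is the case for $n=1$. The equation for
$\theta$ has a positive $C^{n-1,\alpha}$ coefficient, and $\theta$ is the
angle of $\nu$ on $\partial\Om$. By Schauder theory,
$\theta\in C^{n,\alpha}$, so that
$\psi_{\tau\tau}=q\,\tau\cdot\nabla\theta\in C^{n-1,\alpha}$. In local
Lagrangian charts the curves $\Gamma_t$ are the graphs of a
$C^{n,\alpha}$ potential. Hence both integrals in \eqref{eq-om} are
$C^{n-1,\alpha}$ functions of $t$, and so is $\om$. Then
$\Delta\psi=\om(\psi)$ gives $\psi\in C^{n+1,\alpha}$. By induction,
$\psi\in C^\infty(\Ob\setminus\{0\})$ and $\om\in C^\infty((0,\ell])$.

The rescaled function $\psi_\lambda(x)=\psi(\lambda x)/\lambda^2$ has
period $T(\lambda^2t)$ and vorticity function $\om(\lambda^2t)$, and it
satisfies \eqref{quad} and \eqref{speed}. The same argument applies to
it on $\{\frac12<\psi_\lambda<2\}$, uniformly for small $\lambda$.
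Therefore
\begin{equation}\label{scale}
|D^n\psi|\le C_n|x|^{2-n},\qquad |\om^{(n)}(t)|\le C_nt^{-n}
\qquad\mbox{for all }n\ge0 .
\end{equation}

On $\{x_i=0\}\setminus\{0\}$ we have $A_i>0$, by Hopf's lemma for
$\Delta\psi_{x_i}=\om'(\psi)\psi_{x_i}$ inside $\Om$ and by \eqref{H} on
$\partial\Om$. So $\psi$ is admissible. By \eqref{H1a} and weak lower
semicontinuity,
\begin{equation}\label{Hfin}
\int_\Om H\,dx\le C .
\end{equation}

\section{Asymptotic Behavior of the Solution at the Axis}

It remains to prove that $\psi$ is smooth at the origin. By a
\emph{form} we mean a polynomial $\alpha_1x_1^2+\alpha_2x_2^2$. The
argument has four steps.

\medskip
{\bf 1.} {\it The rescaled functions converge to a positive form.}
By \eqref{scale}, the family $\psi_\lambda$ is precompact in
$C^\infty_{\rm loc}(\R^2\setminus\{0\})$ as $\lambda\to0$. Since
$A_i\le C$, estimate \eqref{Hfin} gives
$\int_{B_{\lambda R}}\chi_i|\nabla A_i|^2\to0$ for each $R$. So every
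limit is a form $\frac12(\alpha_1x_1^2+\alpha_2x_2^2)$, and
$\alpha_i>0$ by \eqref{quad}. Comparison of areas gives
$2\pi/\sqrt{\alpha_1\alpha_2}=T(0)$.

By \eqref{ident}, the function $F=\om T-I$ satisfies
$F'=\int_{\Gamma_t}H\,q^{-1}dl+\om T'$. This is integrable by
\eqref{Hfin}, so $F(0+)$ exists. Evaluating $F(\lambda^2)$ along a
convergent sequence of rescalings, we find
\[
F(0+)=(\alpha_1+\alpha_2)T(0)-2\pi\log(\alpha_1\alpha_2).
\]
Thus the sum and the product of $\alpha_1,\alpha_2$ are the same for all
limits. The set of limits has at most two elements and is connected, so
it consists of one form $P_0$. Consequently,
\begin{equation}\label{C2}
D^2\psi(x)\to D^2P_0\quad\mbox{as }x\to0,\qquad
t\om'(t)\to0\quad\mbox{as }t\to0 .
\end{equation}

\medskip
{\bf 2.} {\it A formula for $\om$.}
Let $P=\frac12(x_1^2/b_1^2+x_2^2/b_2^2)$ be a form near $P_0$. Use the
coordinates $x=\sqrt{2t}\,(b_1\cos\xi,b_2\sin\xi)$, in which $P=t$ and
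$dx=b_1b_2\,dt\,d\xi$. Let $\langle\cdot\rangle$ denote the mean in $\xi$
at fixed $t$. On a small ellipse $\{P<t_1\}$, set
\[
\zeta=\psi-P,\quad g=\om-\Delta P,\quad G(t)=\int_0^tg\,ds,\quad
f=\om(\psi)-\om(P),\quad v=\zeta-U_g,
\]
where $U_g$ is the potential of Lemma \ref{lem-ell}. Then
\begin{equation}\label{poisson}
\Delta\zeta=g(P)+f,\qquad \Delta v=f .
\end{equation}
Let $Z=x\cdot\nabla\zeta/(2P)$, so that $\partial_t\psi=1+Z$. Let
$Z_0(t,\xi)$ and $Z_1(t,\xi)$ be the values of $Z$ at the points of the
ray $\xi$ where $P=t$ and $\psi=t$, respectively. The area condition
reads $T(t)=2\pi b_1b_2\langle(1+Z_1)^{-1}\rangle$, or
\[
\langle Z_0\rangle=1-\frac{T(t)}{2\pi b_1b_2}+e(t),\qquad
e:=\Big\langle Z_0-Z_1+\frac{Z_1^2}{1+Z_1}\Big\rangle .
\]
By \eqref{ell2},
$2t\langle Z_0\rangle=b_1b_2G+\langle x\cdot\nabla v\rangle$. Hence
\begin{equation}\label{key}
b_1b_2\,G(t)=2t\Big(1-\frac{T(t)}{2\pi b_1b_2}+e(t)\Big)
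-\langle x\cdot\nabla v\rangle(t).
\end{equation}

\medskip
{\bf 3.} {\it A rate of convergence.} Define
\[
\eta(\lambda)=\min_P\ \sup_{0<|x|\le1}|x|^{-1/2}|\nabla(\psi_\lambda-P)|,
\]
where $P$ ranges over all forms, and let $P_\lambda$ be a minimizer. By
\eqref{C2}, $\eta\to0$ and $P_\lambda\to P_0$ as $\lambda\to0$. Fix
$t_1$ with $\{P_0\le2t_1\}\subset B_1(0)$. We apply Step 2 to
$\psi_\lambda$ and $P=P_\lambda$, with $T(\lambda^2t)$ and
$\om(\lambda^2t)$ in place of $T$ and $\om$. By \eqref{C2},
\[
\mu:=\sup_{B_1(0)}|D^2\zeta|+\sup_{0<t\le2\lambda^2t_1}t|\om'(t)|\to0
\qquad\mbox{as }\lambda\to0 .
\]
We have $|\zeta|\le\eta|x|^{3/2}$, $|Z|\le C\min(\mu,\eta|x|^{-1/2})$,
and $|\nabla Z|\le C\mu/|x|$. The two points defining $Z_0$ and $Z_1$
are at distance at most $C\eta t^{1/4}$. Therefore
\begin{equation}\label{errors}
|f|\le C\mu\eta|x|^{-1/2},\qquad |e(t)|\le C\mu\eta\,t^{-1/4}.
\end{equation}
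Integrating the first equation of \eqref{poisson} over $\{P<t\}$ gives
$|G(t)|\le C\eta t^{3/4}$. By \eqref{ell1}, $|\nabla v|\le C\eta$ on
$\{P<t_1\}$.

Write $v=v_1+h$, where $v_1$ is the Newtonian potential of $f$ on
$\{P<t_1\}$. Both functions are even in each variable. In particular,
$\nabla v_1(0)=0$, and
\[
|\nabla v_1(x)|\le C\int\frac{|x|\,|f(x')|}{|x-x'|\,|x'|}\,dx'
\le C\mu\eta|x|^{1/2}.
\]
The function $h$ is harmonic with $|\nabla h|\le C\eta$. So $\nabla h$
differs from the gradient of a form by $O(\eta|x|^2)$. Inserting these
facts and \eqref{errors} into \eqref{key}, we find a constant $g_0$ with
\[
|G(t)-g_0t|\le C\mu\eta\,t^{3/4}+C(\eta+\lambda^2)t^{3/2}.
\]
Now $\zeta=v_1+h+g_0U_1+U_{g-g_0}$, and $U_1$ is a form. By
\eqref{ell1}, there is a form $Q$ with
\[
|\nabla(\zeta-Q)|\le C\mu\eta|x|^{1/2}+C(\eta+\lambda^2)|x|^2
\qquad\mbox{on }\{P<t_1\}.
\]
For small $\delta>0$, this gives
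\[
\eta(\delta\lambda)\le C(\mu\delta^{-1/2}+\delta)\eta(\lambda)+C\delta\lambda^2 .
\]
Fix first $\delta$ and then $\lambda_0$ so small that the right-hand side
is at most $\frac12\delta^{1/2}\eta(\lambda)+\lambda^2$ for
$\lambda\le\lambda_0$. With $\lambda_j=\delta^j\lambda_0$, iteration gives
$\eta(\lambda_j)\le C\lambda_j^{1/2}$. The coefficients of
$P_{\lambda_j}-P_{\lambda_{j+1}}$ are then $O(\lambda_j^{1/2})$, and by
summation so are those of $P_{\lambda_j}-P_0$. Hence
$|\psi-P_0|\le C|x|^{5/2}$. (From here on, constants may also depend on
$\psi$.) Fix an irrational $\sigma\in(0,\frac12)$. Interpolation with
\eqref{scale} on dyadic annuli yields
\begin{equation}\label{rate}
|D^n(\psi-P_0)|\le C_n|x|^{2+\sigma-n}\qquad\mbox{for all }n\ge0 .
\end{equation}

\medskip
{\bf 4.} {\it Expansions of every order.}
We now use Step 2 for $\psi$ itself, with $P=P_0$. For $\gamma>0$,
consider two classes of functions near the origin:
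\begin{itemize}
\item $\cA_\gamma$ consists of the sums of a polynomial in $x$ with
terms of even degree and a remainder $R$ such that
$|D^nR|\le C_n|x|^{\gamma-n}$ for all $n$;
\item $\cB_\gamma$ consists of the sums of a polynomial in $t$, with
coefficients smooth in $\xi$, and a remainder $R$ such that
$|\partial_t^n\partial_\xi^lR|\le C_{n,l}\,t^{\gamma/2-n}$ for all $n,l$.
\end{itemize}
Then $\cA_\gamma\subset\cB_\gamma$. If $k\in\cB_\gamma$ does not depend on
$\xi$, then $k(P)\in\cA_\gamma$. Call an element \emph{small} if it tends
to zero as $t\to0$. For $\gamma\ge\sigma$ we have three rules.
\begin{itemize}
\item[(a)] The product of two small elements of $\cB_\gamma$ is in
$\cB_{\gamma+\sigma}$.
\item[(b)] If $k,u\in\cB_\gamma$ and $u$ is small, then
$k(t(1+u),\xi)-k(t,\xi)\in\cB_{\gamma+\sigma}$. The inverse of
$t\mapsto t(1+u)$ has the same form as this map.
\item[(c)] If $\gamma$ is not an integer and $\Delta k\in\cA_\gamma$ in a
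full neighborhood of the origin, with $k$ even, then
$k\in\cA_{\gamma+2}$.
\end{itemize}
Rule (a) follows by multiplying out. In (b), each term $t^j$ of $k$ with
$j\ge1$ contributes an element of $\cB_{\gamma+2}$. The remainder of $k$
contributes $u\int_0^1t\,R_t(t(1+su),\xi)\,ds$, which is a remainder of
order $\gamma+\sigma$. The inverse map is compared with the smooth
inverse obtained by dropping the remainder of $u$. For (c), note that
$\cA_\gamma$ lies in the H\"older class $C^\gamma$, so that
$k\in C^{\gamma+2}$. Subtract its Taylor polynomial and apply interior
estimates on dyadic annuli.

Suppose that $\zeta\in\cA_{2+\gamma}$ with $\gamma=j\sigma$. This holds
for $j=1$ by \eqref{rate}. Then $\Delta\psi\in\cB_\gamma$, and $\zeta/P$
and $Z_0$ are small elements of $\cB_\gamma$. Since
$\psi=t(1+\zeta/P)$, rule (b) gives $\om,Z_1\in\cB_\gamma$ and
$Z_0-Z_1\in\cB_{\gamma+\sigma}$. By (a), $e\in\cB_{\gamma+\sigma}$.

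In $f=\om(\psi)-\om(P)$, the polynomial part of $\om$ contributes an
element of $\cA_{2+\gamma}$, and its remainder contributes a remainder
of order $\gamma+\sigma$, as in (b). Thus $f\in\cA_{\gamma+\sigma}$, and
$v\in\cA_{2+\gamma+\sigma}$ by (c). As $T$ is smooth, \eqref{key} gives
$G\in\cB_{2+\gamma+\sigma}$, so that $g(P)\in\cA_{\gamma+\sigma}$. By
\eqref{poisson} and (c), $\zeta\in\cA_{2+\gamma+\sigma}$.

By induction, $\zeta\in\cA_{2+j\sigma}$ and $\om\in\cB_{j\sigma}$ for all
$j$. Hence $\psi\in C^\infty(\Ob)$ and $\om\in C^\infty([0,\ell])$.

\begin{proof}[Proof of Theorem \ref{main}]
We have shown that $\psi$ is smooth, that it minimizes $E$ on
$\mathcal R$, and that (ii) holds. Admissibility and
$D^2\psi(0)=D^2P_0>0$ give (iii), and so $\psi\in\mathcal M$. Since
$V_\psi=V$, Lemma \ref{lem-orbit} shows that $\psi\in\mathcal O$. As
$\mathcal O\subset\mathcal R$, this proves (i).
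\end{proof}

\section{Remarks on the Problem in General Domains}

The symmetry of $\Om$ places the zero sets of $\psi_{x_1}$ and
$\psi_{x_2}$ on the coordinate axes, where the weights $\chi_1$ and
$\chi_2$ vanish. Without it, these zero sets are unknown curves, and
\eqref{ident} has no immediate substitute. We do not know whether
Theorem \ref{main}(i)--(ii) holds in every smooth convex domain.

The theorem produces one smooth minimizer. We do not prove that it is
unique, or that a relaxation dynamics converges to it. Functions
$\psi_0$ with saddle points are not considered.

\appendix
\section{Potentials of Elliptic Layers}

We use the notation of Step 2 in \S6, with $b_1,b_2$ in a compact subset
of $(0,\infty)$. The next lemma rests on Newton's theorem that an
elliptic layer exerts no force in its interior.

\begin{lemma}\label{lem-ell}
For $g\in L^\infty(0,t_1)$, let $G(t)=\int_0^tg\,ds$ and
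\[
U_g(x)=\frac1{2\pi}\int_{\{P<t_1\}}\log\frac{|x-x'|}{|x'|}\;g(P(x'))\,dx'.
\]
Then, in $\{P<t_1\}$, we have $\Delta U_g=g(P)$, the function $U_1$ is a
form, and
\begin{gather}
|\nabla U_g(x)|\le\frac C{|x|}\sup_{s\le P(x)}|G(s)|,\label{ell1}\\
\langle x\cdot\nabla U_g\rangle(t)=b_1b_2\,G(t).\label{ell2}
\end{gather}
\end{lemma}

\begin{proof}
Let $z=x_1+ix_2$ and $\beta=2(b_1^2-b_2^2)$. The map
\[
z_s(X)=\sqrt{s/2}\,\big((b_1+b_2)X+(b_1-b_2)X^{-1}\big)
\]
sends $\{|X|>1\}$ conformally onto $\{P>s\}$, and $X=e^{i\xi}$ on the
boundary. By residues, the mean of $(z-z_s(e^{i\xi}))^{-1}$ in $\xi$ is
zero if $P(x)<s$. If $P(x)>s$, it equals $(z^2-\beta s)^{-1/2}$, with the
branch asymptotic to $1/z$. Therefore
\begin{equation}\label{cauchy}
(\partial_{x_1}-i\partial_{x_2})U_g
=b_1b_2\int_0^{P(x)}\frac{g(s)\,ds}{\sqrt{z^2-\beta s}}.
\end{equation}
The points $\pm\sqrt{\beta s}$ are the foci of $\{P=s\}$, so
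$|z^2-\beta s|\ge c|z|^2$ for $s\le P(x)$. Integration by parts in $s$
gives \eqref{ell1}.

For $s<t$, the function $z/\sqrt{z^2-\beta s}$ with $z=z_t(X)$ is
holomorphic in $\{|X|\ge1\}$ and equals $1$ at infinity. Its mean over
$|X|=1$ is thus $1$. Multiplying \eqref{cauchy} by $z$, averaging, and
taking real parts gives \eqref{ell2}. For $g=1$, \eqref{cauchy} shows
that $U_1$ is homogeneous of degree two. It is also smooth and even in
each variable, so it is a form.
\end{proof}

\section{The Orbit of a Function with One Critical Point}

\begin{lemma}\label{lem-orbit}
If $\psi\in\mathcal M$, then $T_\psi$ is smooth and positive on
$[0,\ell]$. If also $V_\psi=V$, then $\psi\in\mathcal O$.
\end{lemma}

\begin{proof}
The isochore Morse lemma of Colin de Verdi\`ere-Vey \cite{CV} provides
smooth coordinates $z$ near the minimum point, preserving area and
orientation, in which $\psi=h(|z|^2)$ with $h$ smooth and $h'(0)>0$.
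Thus $V_\psi=\pi h^{-1}$ near $t=0$. Together with the coarea formula,
this proves the first claim.

Let $\pi\rho_0^2=|\Om|$. Extend the positive $z_1$-axis to a smooth arc
$\gamma(\rho)$, $0\le\rho\le\rho_0$, transversal to the level curves and
parametrized so that $V_\psi(\psi(\gamma(\rho)))=\pi\rho^2$. Let
$\Phi_\psi(\rho e^{i\xi})$ be the point reached from $\gamma(\rho)$ by
the flow of $\nabla^\perp\psi$ in the fraction $\xi/(2\pi)$ of its
period. Near the origin, $\Phi_\psi$ is the inverse of the chart $z$.
Elsewhere it pulls the area form back to
$(2\pi)^{-1}T_\psi\,d\psi\wedge d\xi=\rho\,d\rho\wedge d\xi$. So
$\Phi_\psi$ is a smooth diffeomorphism of $\overline{B_{\rho_0}(0)}$ onto
$\Ob$ with Jacobian one, and
$\psi\circ\Phi_\psi=V_\psi^{-1}(\pi\rho^2)$. If $V_\psi=V$, then
$\psi=\psi_0\circ\Phi_{\psi_0}\circ\Phi_\psi^{-1}$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{Arnold} V. I. Arnold, The asymptotic Hopf invariant and its
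applications, \emph{Selecta Math. Soviet.} 5 (1986), 327--345
(Russian original, 1974).

\bibitem{AK} V. I. Arnold and B. A. Khesin, \emph{Topological Methods in
Hydrodynamics}, Springer, 1998.

\bibitem{CCF} G.-Q. Chen, J. Chen and M. Feldman, Transonic flows with
shocks past curved wedges for the full Euler equations,
\emph{Discrete Contin. Dyn. Syst.} 36 (2016); arXiv:1505.04416.

\bibitem{CV} Y. Colin de Verdi\`ere and J. Vey, Le lemme de Morse
isochore, \emph{Topology} 18 (1979), 283--293.

\bibitem{CDG} P. Constantin, T. D. Drivas and D. Ginsberg, Flexibility
and rigidity in steady fluid motion, \emph{Comm. Math. Phys.} 385
(2021), 521--563.

\bibitem{DE} T. D. Drivas and T. M. Elgindi, Singularity formation in the
incompressible Euler equation in finite and infinite time,
\emph{EMS Surv. Math. Sci.} 10 (2023), 1--100.

\bibitem{EPP} A. Enciso, J. Pe\~nafiel-Tom\'as and D. Peralta-Salas,
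Steady 3d Euler flows via a topology-preserving convex integration
scheme, arXiv:2501.13632.

\bibitem{EP} A. Enciso and D. Peralta-Salas, Obstructions to topological
relaxation for generic magnetic fields,
\emph{Arch. Ration. Mech. Anal.} 249 (2025).

\bibitem{GG} N. Ghoussoub and C. Gui, On a conjecture of De Giorgi and
some related problems, \emph{Math. Ann.} 311 (1998), 481--491.

\bibitem{GT} D. Gilbarg and N. S. Trudinger, \emph{Elliptic Partial
Differential Equations of Second Order}, 2nd ed., Springer, 1983.

\bibitem{GHS} H. Grad, P. N. Hu and D. C. Stevens, Adiabatic evolution of
plasma equilibrium, \emph{Proc. Nat. Acad. Sci. USA} 72 (1975),
3789--3793.

\bibitem{HN} F. Hamel and N. Nadirashvili, A Liouville theorem for the
Euler equations in the plane, \emph{Arch. Ration. Mech. Anal.} 233
(2019), 599--642.

\bibitem{Hao} C. Hao, Free boundary MHD equilibria with surface tension,
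arXiv:2611.33901.

\bibitem{Kawohl} B. Kawohl, \emph{Rearrangements and Convexity of Level
Sets in PDE}, Lecture Notes in Math. 1150, Springer, 1985.

\bibitem{LS2} P. Laurence and E. Stredulinsky, A bootstrap argument for
Grad generalized differential equations, \emph{Indiana Univ. Math. J.}
38 (1989).

\bibitem{LS3} P. Laurence and E. Stredulinsky, Two-dimensional
magnetohydrodynamic equilibria with prescribed topology,
\emph{Comm. Pure Appl. Math.} 53 (2000), 1177--1200.

\bibitem{Moffatt} H. K. Moffatt, Magnetostatic equilibria and analogous
Euler flows of arbitrarily complex topology. Part 1,
\emph{J. Fluid Mech.} 159 (1985), 359--378.

\bibitem{Temam} R. Temam, Monotone rearrangement of a function and the
Grad-Mercier equation of plasma physics, in \emph{Recent Methods in
Nonlinear Analysis (Rome, 1978)}, Pitagora, 1979.

\bibitem{WV} D. Wirosoetisno and J. Vanneste, Persistence of steady flows
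of a two-dimensional perfect fluid in deformed domains,
\emph{Nonlinearity} 18 (2005), 657--680.

\end{thebibliography}
\end{document}
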